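\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\HH{\mathcal{H}}
\def\eps{\varepsilon}
\def\Lip{\operatorname{Lip}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\dv{\operatorname{div}}

\begin{document}

\title{On Space-Filling Compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe all measures on compact metric spaces that can be carried to the Lebesgue measure of the $m$-dimensional cube by a map with a given H\"older exponent $\alpha<1$. The map can always be chosen injective almost everywhere. Consequently, a compact doubling space has an $\alpha$-H\"older map onto the cube exactly when its $\alpha m$-dimensional Hausdorff measure is positive. In the setting of Arnold's problem, we obtain a $2/3$-H\"older map of the square onto the cube that turns area into volume and covers almost every point once.
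\end{abstract}

\section{Introduction}

The curve of Peano \cite{Peano} does more than fill a square. Its H\"older exponent $\frac12$ is the best possible, the area it sweeps out equals the time spent, and almost every point of the square is visited only once. This article determines which spaces can fill a cube in the same manner.

Put $I=[0,1]$. We give $\R^m$ the $l_\infty$ norm and write $\lambda$ for Lebesgue measure and $\HH^s$ for Hausdorff measure. A map $f$ of a metric space $(X,d)$ to $\R^m$ is \emph{$\alpha$-H\"older with constant $\kappa$} if
$$|f(x)-f(x')|\le\kappa\, d(x,x')^\alpha\qquad(x,x'\in X).$$
Such a map sends a set of diameter $t$ into a cube of volume $\kappa^mt^{\alpha m}$. So an $\frac sm$-H\"older map of $X$ onto $I^m$ can exist only if $\HH^s(X)>0$.

Arnold \cite[problem 1988-5]{Arnold} asked whether the resulting bound $\frac23$ is attained for maps of a square onto a cube. Shchepin \cite{Sch2010} reached every exponent below $\frac nm$ for maps of $I^n$ onto $I^m$, $n<m$. Stong \cite{Stong} had constructed $\frac nm$-H\"older bijections $\Z^n\to\Z^m$, and Semmes \cite[Chapter 9]{Semmes} discussed their scaling limits and what remains of injectivity in the limit. In 2026 Shchepin \cite{Sch2026} and, independently, Badger and Palmer \cite{BP} proved that $I^n$ has an $\frac nm$-H\"older map onto $I^m$. Both follow Stong: a Cartesian power of a special plane curve is projected linearly, and surjectivity comes from the arithmetic of digits. The product structure of the domain is essential in these proofs, and they do not reach the general question:

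\emph{Which compact metric spaces have an $\frac sm$-H\"older map onto $I^m$? Is the condition $\HH^s(X)>0$ sufficient?}

For Lipschitz maps, that is, for $s=m$, this is the opening question of Keleti, M\'ath\'e and Zindulka \cite{KMZ}. In that case positive measure is not sufficient: Vitushkin, Ivanov and Melnikov \cite{VIM} found a plane compactum of positive length with no Lipschitz map onto a segment. For any $s\le m$, the strict inequality $\dim_HX>s$ is sufficient \cite{KMZ,BK}; see also \cite{Zin} for nearly H\"older maps. In the critical dimension, $\HH^s(X)>0$ is known to be sufficient for ultrametric and, more generally, monotone spaces \cite{KMZ}. Recently G\'asp\'ar \cite{Gaspar} solved Laczkovich's problem by mapping every measurable set of positive volume in $\R^n$ onto $I^n$ by a Lipschitz map. Together with \cite{Sch2026,BP}, this settles the case $X\subset\R^n$, $s=n$.

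We answer the question for all $s<m$. The answer comes from a finer question, suggested by the Peano curve:

\emph{Which measures can be carried to the Lebesgue measure of $I^m$ by an $\frac sm$-H\"older map?}

By a measure on a compactum we mean a Borel probability measure. A map $f\colon X\to I^m$ \emph{preserves measure} if $\mu(f^{-1}E)=\lambda(E)$ for all Borel sets $E\subset I^m$. A continuous map with this property is surjective, since its image is closed and has full measure. Call $\mu$ \emph{$s$-divisible with constants $N,A$} if for every $\delta>0$ there is a finite open covering of $X$ such that
\begin{itemize}
\item every point lies in at most $N$ members of the covering;
\item every open ball of radius $\delta$ lies in some member;
\item every member has measure at most $A\delta^s$.
\end{itemize}
The diameters of the members are not restricted, and the definition does not mention $m$.

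\begin{theorem}\label{th-main}
Let $\mu$ be a measure on a compact metric space $X$, let $m$ be a natural number, and let $0<s<m$. The following are equivalent:
\begin{enumerate}
\item $\mu$ is $s$-divisible;
\item there is a measure-preserving $\frac sm$-H\"older map $X\to I^m$;
\item there is such a map that is injective on a Borel set of full measure.
\end{enumerate}
If the constants in the first condition are $N,A$, then the H\"older constant in the third can be taken to be $C(s,m,N)A^{1/m}$.
\end{theorem}

\begin{theorem}\label{th-onto}
Let $0<s<m$. A compact metric space $X$ has an $\frac sm$-H\"older map onto $I^m$ if and only if it carries an $s$-divisible measure. If $X$ is a compactum of finite Nagata dimension (for instance, a doubling one) or a Borel subset of a Euclidean space, then such a map exists if and only if $\HH^s(X)>0$.
\end{theorem}

The second assertion fails for $s=m=1$ by \cite{VIM}. It also fails for general compacta, whatever $s$ and $m$ are (Theorem \ref{th-counter}).

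A measure is \emph{$s$-regular} if $c^{-1}t^s\le\mu(B(x,t))\le ct^s$ for some $c$, all $x\in X$ and all $t\in(0,1]$. For such measures we recover all the properties of the Peano curve listed above.

\begin{theorem}\label{th-reg}
Let $\mu$ be an $s$-regular measure on a compact metric space $X$, and let $m>s$. There is an $\frac sm$-H\"older map $f$ of $X$ onto $I^m$ such that
\begin{enumerate}
\item $\lambda(f(E))=\mu(E)$ for every Borel set $E\subset X$;
\item almost every point of $I^m$ has exactly one preimage;
\item the number of preimages of a point is uniformly bounded.
\end{enumerate}
\end{theorem}

The case $X=I^n$ strengthens the main theorem of \cite{Sch2026} and \cite{BP}, and our proof does not use that theorem. For comparison, the map onto the cube in \cite{Sch2026} ends by folding a cylinder in two, so it covers almost every point at least twice. Theorem \ref{th-reg} applies equally to maps of the Sierpi\'nski carpet onto a square and of the Menger sponge onto a cube. We also obtain a version of Stong's theorem for arbitrary finite subsets of a lattice (Theorem \ref{th-lattice}).

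The map is built by successive approximation. Suppose that a Lipschitz map spreads $\mu$ almost evenly at a scale $r$. We add a rapidly oscillating random field of amplitude $r$. The expected image of $\mu$ then has a smooth density, which a diffeomorphism of the cube makes exactly constant. Some realization of the field has small fluctuations everywhere, and it spreads $\mu$ almost evenly at a much smaller scale $r/L$. The step multiplies the Lipschitz bound by a number independent of $L$, while the exponent $\frac sm$ allows the factor $L^{m/s-1}$. This is where $s<m$ is used.

Several ingredients are borrowed. The diffeomorphism is Moser's \cite{Moser}; H\"older maps with prescribed Jacobian were built scale by scale by Rivi\`ere and Ye \cite{RY}. Evenness is measured by a vector field of prescribed divergence, as in Sodin and Tsirelson \cite{ST}. The realization is chosen by the Lov\'asz local lemma \cite{EL}, which Naor and Neiman \cite{NN} applied at successive scales to embed snowflakes of doubling spaces. Injectivity comes from a Baire argument with points of continuity, familiar from convex integration \cite{Kirchheim,DS}.

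\section{Noise}

Throughout, $X$ is a compact metric space with a measure $\mu$. Balls $B(x,t)$ are open, $\|f-g\|$ is the uniform distance between maps, and the coordinates of a vector $y$ are $y^1,\dots,y^m$.

\subsection{Coverings.}

\paragraph{The standard covering.}
The \emph{standard $r$-covering} of $\R^m$ consists of the cubes $B(2rz,2r)$, $z\in\Z^m$. A point lies in at most $2^m$ of them. Every point is within distance $r$ of some center, so every ball of radius $r$ lies in one of the cubes.

\begin{lem}\label{necessity}
If there is a measure-preserving $\frac sm$-H\"older map $f\colon X\to I^m$ with constant $\kappa$, then $\mu$ is $s$-divisible with constants $2^m,(4\kappa)^m$.
\end{lem}
\begin{proof}
Given $\delta$, put $r=\kappa\delta^{s/m}$ and take the preimages of those cubes of the standard $r$-covering that meet $I^m$. We have $f(B(x,\delta))\subset B(f(x),r)$, and each preimage has measure at most $(4r)^m=(4\kappa)^m\delta^s$.
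\end{proof}

\paragraph{Nagata dimension.}
We use the following form of the definition (cf.\ \cite{LS}). The compactum $X$ has \emph{finite Nagata dimension} if there are $N,c$ such that for every $\delta>0$ it has a finite open covering of multiplicity at most $N$ by sets of diameter at most $c\delta$, with every ball of radius $\delta$ contained in a member.

A space is \emph{doubling} if every ball is covered by a bounded number of balls of half the radius. A doubling compactum has finite Nagata dimension: take the balls of radius $2\delta$ centered at the points of a maximal $\delta$-separated set.

\begin{lem}\label{nagata}
If $X$ has finite Nagata dimension and $\mu(E)\le A(\diam E)^s$ for all Borel sets $E$, then $\mu$ is $s$-divisible.
\end{lem}
\begin{proof}
The members of the covering just described have measure at most $Ac^s\delta^s$.
\end{proof}

\subsection{A random field.}

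\paragraph{Folding.}
For real $t$ put $\pi(t)=\dist(t,2\Z)$. Applied in each coordinate, this gives the \emph{folding} $\pi\colon\R^m\to I^m$. The folding is $1$-Lipschitz and fixes the points of $I^m$. If a random vector is uniformly distributed modulo $2\Z^m$, its folding is uniformly distributed on $I^m$.

\paragraph{The density $\rho$.}
Let $\rho$ be the density of the mean of five independent vectors, each uniform on $[-1,1]^m$. It is a product of $m$ even splines of class $C^3$. It is positive on $(-1,1)^m$ and zero elsewhere. For a multi-index $a$, the symbol $|a|$ denotes the sum of its entries. We call $a$ \emph{admissible} if no entry exceeds $3$. For admissible $a$, the derivative $\partial^a\rho$ is continuous and vanishes outside $(-1,1)^m$.

\begin{lem}\label{noise}
Let $\mu$ be $s$-divisible with constants $N,A$, let $r,\delta>0$, and let $f\colon X\to I^m$ satisfy $\Lip f\le r/\delta$. There is a random map $\xi\colon X\to[-1,1]^m$, depending continuously on finitely many independent parameters uniform on $[0,2]$, such that
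\begin{enumerate}
\item[(a)] each $\xi(x)$ has density $\rho$;
\item[(b)] $\Lip\xi\le2^{m+3}N/\delta$ for every realization;
\item[(c)] for each $x$, the vectors $\xi(x)$ and $\xi(x')$ are independent for all $x'$ outside a set of measure at most $NA\delta^s$;
\item[(d)] the restrictions of $\xi$ to sets $E,E'$ are independent if $\dist(f(E),f(E'))\ge4r$.
\end{enumerate}
\end{lem}
\begin{proof}
Take the covering that divisibility provides for $\delta$. For a member $U$ and $z\in\Z^m$ put
$$\varphi_{U,z}(x)=\min\left\{1,\ \frac{\dist(x,X\setminus U)}{\delta},\ \Bigl(2-\frac{|f(x)-2rz|}{r}\Bigr)_+\right\},$$
where the distance to the empty set is infinite. These functions are $\frac1\delta$-Lipschitz, and only finitely many are not identically zero. At each point at most $2^mN$ of them are nonzero and at least one equals $1$. Let $\theta_{U,z}$ be independent and uniform on $[0,2]$, and set
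$$\zeta(x)=2\,\pi\Bigl(\sum_{U,z}\theta_{U,z}\varphi_{U,z}(x)\Bigr)-1.$$
For fixed $x$, one term of the sum is uniform on $[0,2]$ and independent of the others. So the sum is uniform modulo $2$, and $\zeta(x)$ is uniform on $[-1,1]$. At most $2^{m+1}N$ terms are nonzero at one of two given points, whence $\Lip\zeta\le2^{m+3}N/\delta$.

Take $5m$ independent copies of $\zeta$, divide them into $m$ groups of five, and let the coordinates of $\xi$ be the means of the groups. Then (a) and (b) hold. The value $\xi(x)$ involves only the parameters with indices $(U,z)$ such that $x\in U$ and $|f(x)-2rz|<2r$. If $x'$ lies outside the at most $N$ members containing $x$, or if $|f(x)-f(x')|\ge4r$, then $\xi(x)$ and $\xi(x')$ have no parameter in common. This gives (c) and (d).
\end{proof}

\section{Balanced maps}

In this section $0<r\le5$. The numbers $c_1,c_2,\tau$ and $\eta=\frac1{16m}$ depend only on $m$.

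\subsection{Densities and fluxes.}

\paragraph{Reflections.}
The boundary of the cube is handled by reflection. Let $\Gamma$ be the group of maps $y\mapsto(\pm y^1+2k_1,\dots,\pm y^m+2k_m)$ with integer $k_i$, and let $\dot\gamma$ be the linear part of $\gamma\in\Gamma$. The cubes $\gamma I^m$ tile $\R^m$, and $\pi\circ\gamma=\pi$. As the folding is $1$-Lipschitz,
\begin{equation}\label{reflect}
|y-\gamma z|\ge|y-z|\qquad(y,z\in I^m,\ \gamma\in\Gamma).
\end{equation}
A vector field $V$ on $\R^m$ is \emph{symmetric} if $V(\gamma y)=\dot\gamma V(y)$ for all $\gamma\in\Gamma$. For a symmetric field of class $C^2$ put
$$\|V\|_r=\max_{|a|\le2}\ \sup_y\ r^{|a|-1}|\partial^aV(y)|.$$
By symmetry, the supremum over $\R^m$ equals the supremum over $I^m$.

\paragraph{The kernel.}
Put $\rho_r(y)=r^{-m}\rho(y/r)$ and
$$K_r(y,z)=\sum_{\gamma\in\Gamma}\rho_r(y-\gamma z).$$
At most $10^m$ elements $\gamma$ satisfy $|y-\gamma z|<r$. Since $\rho$ is even in each coordinate, $\rho_r(\gamma y-\gamma z)=\rho_r(y-z)$. Hence $K_r(\cdot,z)$ is $\Gamma$-invariant, and its restriction to $I^m$ is the density of $\pi(z+r\xi)$, where $\xi$ is a random vector with density $\rho$. We also have
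\begin{equation}\label{kernel}
\int_{I^m}K_r(y,z)\,dz=1,\qquad K_5\equiv1.
\end{equation}
The first identity follows from the tiling. The second holds because $z+5\xi$ is uniform modulo $2\Z^m$.

\paragraph{The flux.}
For $z,z'\in I^m$ put $z_t=(1-t)z+tz'$ and define a vector field in the variable $y$:
$$J_r(y;z,z')=-\sum_{\gamma\in\Gamma}(\gamma z'-\gamma z)\int_0^1\rho_r(y-\gamma z_t)\,dt.$$

\begin{lem}\label{flux}
This field is symmetric, and $\dv J_r(y;z,z')=K_r(y,z')-K_r(y,z)$. For admissible $a$ and $y\in I^m$,
$$|\partial^aJ_r(y;z,z')|\le c_1|z-z'|\,r^{-m-|a|},$$
and the left side is zero if $|y-z|\ge r+|z-z'|$.
\end{lem}
\begin{proof}
To evaluate the field at $\gamma_0y$, replace $\gamma$ by $\gamma_0\gamma$ in the sum; this gives the symmetry. The divergence is found by integrating the identity
$$\frac d{dt}\rho_r(y-\gamma z_t)=-(\gamma z'-\gamma z)\cdot\nabla\rho_r(y-\gamma z_t).$$
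The bound holds with $c_1=10^m\max_a\sup|\partial^a\rho|$. Finally, if $|y-z|\ge r+|z-z'|$, then $|y-\gamma z_t|\ge|y-z_t|\ge r$ by \eqref{reflect}, and every term vanishes.
\end{proof}

\subsection{Balance.}

For a continuous map $f\colon X\to I^m$, its \emph{density at scale $r$} is
$$u_{f,r}(y)=\int_XK_r(y,f(x))\,d\mu(x).$$
We call $f$ \emph{$(r,\beta)$-balanced} if $u_{f,r}=1+\dv V$ for a symmetric $C^2$ field with $\|V\|_r\le\beta$. By \eqref{kernel}, every continuous map is $(5,\eta)$-balanced.

\begin{lem}\label{mass}
If $f$ is $(r,\eta)$-balanced, then $\mu\{x: |f(x)-y|\le4r\}\le c_2r^m$ for every $y$.
\end{lem}
\begin{proof}
For every $y'\in\R^m$,
$$2\ge1+m\eta\ge u_{f,r}(y')\ge r^{-m}\min_{|z|\le1/2}\rho(z)\cdot\mu\{x:|f(x)-y'|\le r/2\}.$$
It remains to cover a cube of side $8r$ by $8^m$ cubes of side $r$.
\end{proof}

Put $\tau=\min\{1,\eta/(c_1c_2)\}$.

\begin{lem}\label{stable}
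If $f$ is $(r,\eta)$-balanced, then every continuous $g\colon X\to I^m$ with $\|g-f\|\le\tau r$ is $(r,2\eta)$-balanced.
\end{lem}
\begin{proof}
By Lemma \ref{flux}, the field $V'(y)=\int J_r(y;f(x),g(x))\,d\mu(x)$ is symmetric and has divergence $u_{g,r}-u_{f,r}$. For $y\in I^m$, only points $x$ with $|f(x)-y|\le2r$ contribute to $\partial^aV'(y)$. Lemmas \ref{flux} and \ref{mass} give $|\partial^aV'(y)|\le c_1c_2\tau r^{1-|a|}$, so $\|V'\|_r\le\eta$.
\end{proof}

The next lemma is Moser's construction \cite{Moser}, with the estimates that we need.

\begin{lem}\label{moser}
If $g$ is $(r,2\eta)$-balanced, there is a homeomorphism $T$ of $I^m$ such that $T$ and $T^{-1}$ are $2$-Lipschitz, $\|T-\mathrm{id}\|\le r$, and for every continuous function $h$ on $I^m$
\begin{equation}\label{exact}
\int_X\int_{\R^m}h\bigl(T\pi(g(x)+rz)\bigr)\rho(z)\,dz\,d\mu(x)=\int_{I^m}h\,d\lambda.
\end{equation}
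\end{lem}
\begin{proof}
Write $u_{g,r}=1+\dv V$ with $\|V\|_r\le\frac1{8m}$. For $t\in[0,1]$ put $u_t=1+(1-t)\dv V$ and $v_t=V/u_t$. Then $u_t\ge\frac12$ and $|\partial_ju_t|\le\frac1{8r}$. Therefore
$$|v_t|\le r,\qquad|\partial_jv_t|\le2\cdot\frac1{8m}+4\cdot\frac r{8m}\cdot\frac1{8r}\le\frac1{2m}.$$
Thus $v_t$ is a $\frac12$-Lipschitz field of class $C^1$. Let $\Phi_t$ be its flow, $\Phi_0=\mathrm{id}$. The diffeomorphism $\Phi_1$ moves points by at most $r$, and both it and its inverse have Lipschitz constant at most $e^{1/2}<2$. By symmetry, $V^i=0$ on the hyperplanes $y^i\in\Z$. The flow preserves these hyperplanes, so $\Phi_1(I^m)=I^m$. Let $T$ be the restriction of $\Phi_1$ to the cube.

Since $\partial_tu_t+\dv(u_tv_t)=0$, Liouville's formula shows that $u_t(\Phi_ty)\det D\Phi_t(y)$ does not depend on $t$. Hence $\det DT=u_{g,r}$. The left side of \eqref{exact} equals $\int_{I^m}h(Ty)u_{g,r}(y)\,dy$, and a change of variables completes the proof.
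\end{proof}

\subsection{Passing to a smaller scale.}

We use the local lemma in its original form \cite{EL}. \emph{Let each of finitely many events have probability at most $\frac1{4D}$, where $D\ge1$, and be independent of the $\sigma$-algebra generated by all but at most $D$ of the other events. Then with positive probability none of the events occurs.}

The following lemma treats three perturbations of a map with the same noise. One would be enough to obtain a measure-preserving map; the other two serve for injectivity.

\begin{lem}\label{step}
For every $L\ge2$ there is $\eps=\eps(m,L)>0$ with the following property. Let $\mu$ be $s$-divisible with constants $N,A$, let $f$ be $(r,\eta)$-balanced, and let $\delta>0$ satisfy
$$\Lip f\le r/\delta,\qquad NA\delta^s\le\eps r^m.$$
Let $g_0,g_1,g_2\colon X\to I^m$ be continuous maps with $\|g_j-f\|\le\tau r$, and let $T_j$ be the homeomorphisms given for them by Lemmas \ref{stable} and \ref{moser}. Then there is a map $\xi\colon X\to[-1,1]^m$ with $\Lip\xi\le2^{m+3}N/\delta$ such that all three maps
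$$F_j=T_j\circ\pi\circ(g_j+r\xi)$$
are $(r/L,\eta)$-balanced and satisfy $\|F_j-f\|\le3r$.
\end{lem}
\begin{proof}
Let $\xi$ be the random map of Lemma \ref{noise}. The maps $T_j$ are not random, and $\|F_j-f\|\le r+r+\tau r\le3r$ for every realization. Put $r'=r/L$. Below, $C$ denotes various numbers depending only on $m$ and $L$. All integrands are continuous functions on compact sets, so we may exchange integrals and differentiate under them.

\emph{The field.} Apply \eqref{exact} to $h=K_{r'}(y,\cdot)$. By Lemma \ref{noise}(a) and \eqref{kernel}, we obtain $\E\,u_{F_j,r'}(y)=1$ for all $y$. Define
\begin{gather*}
W_j(x,y)=J_{r'}(y;f(x),F_j(x))-\E\,J_{r'}(y;f(x),F_j(x)),\\
V_j(y)=\int_XW_j(x,y)\,d\mu(x).
\end{gather*}
By Lemma \ref{flux}, the field $V_j$ is symmetric and
$$\dv V_j=u_{F_j,r'}-\E\,u_{F_j,r'}=u_{F_j,r'}-1.$$
So it suffices to find a realization with $\|V_j\|_{r'}\le\eta$ for $j=0,1,2$.

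\emph{The estimate at a point.} Fix $y\in I^m$ and an admissible $a$. The vector $\partial_y^aW_j(x,y)$ has mean zero and depends on the realization only through $\xi(x)$. By Lemma \ref{flux}, it is bounded by $Cr^{1-m-|a|}$ and is zero unless $|f(x)-y|\le4r$. For each coordinate $i$,
$$\E|\partial^aV_j^i(y)|^2=\int_X\int_X\E\bigl[\partial_y^aW_j^i(x,y)\,\partial_y^aW_j^i(x',y)\bigr]\,d\mu(x')\,d\mu(x).$$
By Lemma \ref{mass}, the points $x$ that contribute lie in a set of measure at most $c_2r^m$. By Lemma \ref{noise}(c), for each $x$ the points $x'$ that contribute lie in a set of measure at most $\eps r^m$. Consequently,
\begin{equation}\label{variance}
\E|\partial^aV_j^i(y)|\le\bigl(\E|\partial^aV_j^i(y)|^2\bigr)^{1/2}\le C\sqrt\eps\,r^{1-|a|}.
\end{equation}

\emph{The estimate on a cell.} Divide $I^m$ into cubic cells of side $\ell=1/\lceil1/r\rceil$. As $r\le5$, we have $r/6\le\ell\le r$. On a segment of length $\ell$, every $C^1$ function satisfies $\sup|h|\le\ell^{-1}\int|h|+\int|h'|$. Using this in each variable, we get for a cell $Q$
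$$\sup_Q|h|\le\sum_{b\in\{0,1\}^m}\ell^{|b|-m}\int_Q|\partial^bh|\,d\lambda,$$
provided that the derivatives involved are continuous. Take $h=\partial^aV_j^i$ with $|a|\le2$. All the multi-indices $a+b$ are admissible, so \eqref{variance} yields $\E\sup_Q|\partial^aV_j^i|\le C\sqrt\eps\,r^{1-|a|}$. Call the cell $Q$ \emph{bad} if
$$(r')^{|a|-1}\sup_Q|\partial^aV_j^i|>\eta$$
for some $i$, $j$ and $|a|\le2$. By Markov's inequality, a given cell is bad with probability at most $C\sqrt\eps$. Choose $\eps$ so that this is at most $1/(4\cdot145^m)$.

\emph{All cells at once.} Whether $Q$ is bad is determined by the restriction of $\xi$ to the set $E_Q=\{x:\dist(f(x),Q)\le4r\}$. Apply Lemma \ref{noise}(d) to $E_Q$ and the union of the sets $E_{Q'}$ with $\dist(Q,Q')\ge12r$. It shows that the event ``$Q$ is bad'' is independent of the $\sigma$-algebra generated by the corresponding events for these $Q'$. Since $12r\le72\ell$, at most $145^m$ cells remain. By the local lemma, some realization has no bad cells.
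\end{proof}

\section{Tree of maps}

In this section $\mu$ is $s$-divisible with constants $N,A$, and $\alpha=s/m<1$.

\subsection{Construction.}

\paragraph{Scales.}
Put
$$M=6+2^{m+4}N,\qquad L=\max\{200/\tau,\ M^{\alpha/(1-\alpha)}\},$$
and take $\eps=\eps(m,L)$ from Lemma \ref{step}. For $k\ge0$ define $r_k=5L^{-k}$, and define $\delta_k$ by the equation $NA\delta_k^s=\eps r_k^m$. Then
\begin{equation}\label{scales}
r_k=(NA/\eps)^{1/m}\delta_k^\alpha,\qquad\frac{r_{k+1}}{\delta_{k+1}}=L^{1/\alpha-1}\frac{r_k}{\delta_k}\ge M\frac{r_k}{\delta_k}.
\end{equation}

\paragraph{Test sets.}
Fix a countable dense subset of $X$. The closed balls with centers in it and positive rational radii are called \emph{test sets}. They separate the points of $X$. Arrange them in a sequence $S_0,S_1,\dots$ in which each occurs infinitely often, and put $\chi_k(x)=(1-\dist(x,S_k)/\delta_k)_+$.

\paragraph{Branching.}
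To every word $\omega$ of length $k$ in the alphabet $\{0,1,2\}$ we assign an $(r_k,\eta)$-balanced map $f_\omega$ with $\Lip f_\omega\le r_k/\delta_k$. The empty word receives a constant map. Suppose that $f=f_\omega$ has been defined. Let $e=(1,0,\dots,0)$, $q_0=0$, $q_1=\cos$, $q_2=-\sin$, and put
\begin{equation}\label{branch}
g_j(x)=\pi\Bigl(f(x)+\tau r_k\,\chi_k(x)\,q_j\Bigl(\frac{f^1(x)}{2r_k}\Bigr)e\Bigr),\qquad j=0,1,2.
\end{equation}
Then $\|g_j-f\|\le\tau r_k$ and $\Lip g_j\le(1+\frac32\tau)r_k/\delta_k\le3r_k/\delta_k$. Apply Lemma \ref{step} with $r=r_k$, $\delta=\delta_k$, and set $f_{\omega j}=F_j$. These maps are $(r_{k+1},\eta)$-balanced, and by \eqref{scales}
$$\Lip f_{\omega j}\le2(3+2^{m+3}N)\frac{r_k}{\delta_k}=M\frac{r_k}{\delta_k}\le\frac{r_{k+1}}{\delta_{k+1}}.$$
So the construction continues indefinitely.

\paragraph{Limits.}
Let $\Sigma$ be the compact space of sequences $\sigma=(\sigma_0,\sigma_1,\dots)$ with terms in $\{0,1,2\}$, and let $\sigma|k=(\sigma_0,\dots,\sigma_{k-1})$. Since $\|f_{\sigma|(k+1)}-f_{\sigma|k}\|\le3r_k$, the maps $f_{\sigma|k}$ converge to a map $f_\sigma\colon X\to I^m$, and
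\begin{equation}\label{tail}
\|f_\sigma-f_{\sigma|k}\|\le6r_k.
\end{equation}
In particular, $f_\sigma$ depends continuously on $\sigma$ in the uniform metric.

\begin{lem}\label{limit}
Every $f_\sigma$ preserves measure and is $\alpha$-H\"older with constant $\kappa=13L(NA/\eps)^{1/m}$.
\end{lem}
\begin{proof}
If $\delta_{k+1}<d(x,x')\le\delta_k$, then by \eqref{tail} and \eqref{scales}
$$|f_\sigma(x)-f_\sigma(x')|\le12r_k+\delta_k\Lip f_{\sigma|k}\le13Lr_{k+1}\le\kappa\,d(x,x')^\alpha.$$
If $d(x,x')>\delta_0$, the left side is at most $1<r_0\le\kappa\,d(x,x')^\alpha$.

Now write \eqref{exact} for $g=f_{\sigma|k}$ and $r=r_k$. Where $\rho(z)\ne0$, the argument of $h$ is within $8r_k$ of $f_\sigma(x)$. Letting $k\to\infty$, we obtain $\int h\circ f_\sigma\,d\mu=\int_{I^m}h\,d\lambda$ for every continuous $h$.
\end{proof}

\subsection{Choosing a branch.}

Fix a test set $S$. We shall show that, for a typical branch $\sigma$, the value $f_\sigma(x)$ almost surely determines whether $x\in S$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ in this subsection are those of $L^1(\mu)$ and $L^2(\mu)$.

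As $f_\sigma$ preserves measure, the functions $h\circ f_\sigma$ with $h\in L^2(I^m)$ form a closed subspace $\mathcal L_\sigma\subset L^2(\mu)$. Those with continuous $h$ are dense in it. The image of $\mu|_S$ under $f_\sigma$ is at most $\lambda$, so it has a density $p_\sigma$ with $0\le p_\sigma\le1$. By the definition of $p_\sigma$, the \emph{remainder}
$$w_\sigma=1_S-p_\sigma\circ f_\sigma$$
is orthogonal to $\mathcal L_\sigma$. It is nonnegative on $S$, nonpositive off $S$, bounded by $1$ in absolute value, and has integral zero. Hence
\begin{equation}\label{half}
\int_Sw_\sigma\,d\mu=\tfrac12\|w_\sigma\|_1.
\end{equation}

\begin{lem}\label{baire}
The map $\sigma\mapsto w_\sigma\in L^2(\mu)$ is continuous at every point of a dense $G_\delta$ subset of $\Sigma$.
\end{lem}
\begin{proof}
The function $D(\sigma)=\|w_\sigma\|_2^2$ is the infimum, over continuous $h$, of the continuous functions $\sigma\mapsto\|1_S-h\circ f_\sigma\|_2^2$. It is thus upper semicontinuous, and by Baire's theorem its points of continuity form a dense $G_\delta$. Let $\sigma$ be one of them. Given $t>0$, choose a continuous $h$ with $\|(p_\sigma-h)\circ f_\sigma\|_2<t$. By orthogonality,
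$$\|(p_{\sigma'}-h)\circ f_{\sigma'}\|_2^2=\|1_S-h\circ f_{\sigma'}\|_2^2-D(\sigma').$$
The right side is continuous at $\sigma'=\sigma$, so it is less than $t^2$ near $\sigma$. For $\sigma'$ close enough to $\sigma$ we get
$$\|w_{\sigma'}-w_\sigma\|_2\le2t+\|h\circ f_{\sigma'}-h\circ f_\sigma\|_2<3t.$$
\end{proof}

\begin{lem}\label{vanish}
If $\sigma$ is a point of continuity of the map $\sigma\mapsto w_\sigma$, then $w_\sigma=0$.
\end{lem}
\begin{proof}
Write $w=w_\sigma$. Let $k$ tend to infinity through the indices with $S_k=S$. Put $r=r_k$ and $f=f_{\sigma|k}$, and let $g_j,T_j,\xi,F_j$ be the objects used in the branching at the word $\sigma|k$. Put $G_j=\pi(g_j+r\xi)=T_j^{-1}\circ F_j$ and
$$\Psi=\sin\frac{G_1^1}{2r}-\sin\frac{G_0^1}{2r}+\cos\frac{G_2^1}{2r}-\cos\frac{G_0^1}{2r}.$$
We estimate $\int w\Psi\,d\mu$ from both sides.

\emph{Upper bound.} Let $\sigma(k,j)$ be the sequence $\sigma$ with $\sigma_k$ replaced by $j$. These sequences tend to $\sigma$, so $\|w-w_{\sigma(k,j)}\|_1\to0$. By \eqref{tail}, $\|f_{\sigma(k,j)}-F_j\|\le6r/L$, whence
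$$\|T_j^{-1}\circ f_{\sigma(k,j)}-G_j\|\le12r/L.$$
Let $\psi$ be the sine or the cosine. The function $\psi\bigl((T_j^{-1}\circ f_{\sigma(k,j)})^1/2r\bigr)$ is bounded by $1$ and lies in $\mathcal L_{\sigma(k,j)}$, so it is orthogonal to $w_{\sigma(k,j)}$. It differs from $\psi(G_j^1/2r)$ by at most $6/L$. Thus
$$\Bigl|\int w\,\psi(G_j^1/2r)\,d\mu\Bigr|\le\frac6L\|w\|_1+\|w-w_{\sigma(k,j)}\|_1.$$
Adding four such inequalities, we obtain
\begin{equation}\label{upper}
\int w\Psi\,d\mu\le\frac{24}L\|w\|_1+o(1).
\end{equation}

\emph{Lower bound.} Let $E_k$ be the set of points $x$ such that $0<\dist(x,S)<\delta_k$ or $\dist(f_\sigma(x),\partial I^m)\le8r$. Since $S$ is closed and $f_\sigma$ preserves measure, $\mu(E_k)\to0$. Outside $S\cup E_k$ we have $\chi_k=0$. There $G_0=G_1=G_2$, because the noise is common to the three maps, and so $\Psi=0$.

Let $x\in S\setminus E_k$. Then $\chi_k(x)=1$, and $f(x)$ is farther than $2r$ from $\partial I^m$. Hence the foldings in \eqref{branch} and in the definition of $G_j$ do not move the points concerned. With $t=\tau/2$, $\beta=f^1(x)/2r$ and $\beta'=\beta+\xi^1(x)/2$, we have $G_j^1(x)/2r=\beta'+tq_j(\beta)$. By Taylor's formula,
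\begin{align*}
\Psi(x)&=\sin(\beta'+t\cos\beta)-\sin\beta'+\cos(\beta'-t\sin\beta)-\cos\beta'\\
&\ge t\cos(\beta'-\beta)-\frac{t^2}2\ge\frac78t-\frac14t\ge\frac\tau4,
\end{align*}
since $|\beta'-\beta|\le\frac12$ and $t\le\frac12$. On $E_k$ we have $|w\Psi|\le4$. As $w\ge0$ on $S$, equality \eqref{half} gives
\begin{equation}\label{lower}
\int w\Psi\,d\mu\ge\frac\tau8\|w\|_1-o(1).
\end{equation}
By the choice of $L$, we have $24/L<\tau/8$. So \eqref{upper} and \eqref{lower} force $\|w\|_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
The third condition implies the second, and the second implies the first by Lemma \ref{necessity}. Assume the first. There are countably many test sets, so by Lemmas \ref{baire} and \ref{vanish} and Baire's theorem there is a branch $\sigma$ for which the remainders of all test sets vanish. Thus, outside a single Borel null set, the indicator of every test set is a function of $f_\sigma$. Test sets separate points, so $f_\sigma$ is injective outside that null set. Lemma \ref{limit} gives the other properties; the numbers $L$ and $\eps$ in its constant depend only on $s,m,N$.
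\end{proof}

\section{Fractals and lattices}

\subsection{Maps onto a cube.}

We need Frostman's lemma \cite[Theorems 8.8 and 8.17]{Mattila}. \emph{If $X$ is a compact metric space or a Borel subset of a Euclidean space, and $\HH^s(X)>0$, then some compact subset of $X$ carries a measure with $\mu(E)\le A(\diam E)^s$ for a constant $A$ and all Borel sets $E$.}

\begin{proof}[Proof of Theorem \ref{th-onto}]
An $s$-divisible measure gives a surjection by Theorem \ref{th-main}. Conversely, let $f$ be an $\frac sm$-H\"older map of the compactum $X$ onto $I^m$. Take finitely supported measures on $I^m$ that converge weakly to $\lambda$, and lift them to $X$ by choosing preimages of their atoms. A subsequence of the lifts converges weakly to a measure whose image is $\lambda$. This measure is $s$-divisible by Lemma \ref{necessity}.

The necessity of $\HH^s(X)>0$ was noted in the introduction. If this condition holds and $X$ is of one of the two stated kinds, then Frostman's lemma, Lemma \ref{nagata} and Theorem \ref{th-main} give an $\frac sm$-H\"older map $f$, with some constant $\kappa$, of a compact set $Y\subset X$ onto $I^m$. The formula
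$$x\mapsto\min\Bigl\{1,\ \inf_{y\in Y}\bigl(f^i(y)+\kappa\,d(x,y)^{s/m}\bigr)\Bigr\}$$
extends each coordinate to $X$ with the same exponent and constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-reg}]
A compactum with an $s$-regular measure is doubling. Moreover, $\mu(E)\le A(\diam E)^s$ for some $A$, and $\mu$ is comparable to $\HH^s$ (see \cite[Chapter 8]{Heinonen}). By Lemma \ref{nagata} and Theorem \ref{th-main}, there is a measure-preserving $\frac sm$-H\"older map $f$, with some constant $\kappa$, that is injective outside a Borel null set $Z$.

Since $\HH^s(Z)=0$, we have $\lambda(f(Z))=0$. Every point of $I^m\setminus f(Z)$ has exactly one preimage, which proves the second assertion.

For a Borel set $E$, the set $f(E\setminus Z)$ is Borel, being a continuous injective image of a Borel set. Its preimage lies between $E\setminus Z$ and $E\cup Z$. Hence $\lambda(f(E))=\lambda(f(E\setminus Z))=\mu(E)$.

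Finally, let a point have $k$ distinct preimages. For small $t$, the balls of radius $t$ around them are disjoint and are mapped into one cube of side $2\kappa t^{s/m}$. So $kc^{-1}t^s\le(2\kappa)^mt^s$, and $k\le c(2\kappa)^m$.
\end{proof}

\subsection{A compactum that fills no cube.}

An unpublished abstract example for Lipschitz maps, due to Konyagin, is mentioned in \cite{KMZ}. The example below works for all $m$ at once and rests on concentration of measure.

\paragraph{Hamming cubes.}
Give $\{0,1\}^n$ the uniform probability $P$, and let $H(a,b)$ be the proportion of coordinates in which $a$ and $b$ differ. If a function changes by at most $1/n$ when one coordinate is changed, its variance is at most $\frac1{4n}$ \cite[Corollary 3.2]{BLM}. Apply this to $g=H(\cdot,Y)$, where $P(Y)\ge\frac12$. The variance equals $\frac12\E(g(a)-g(b))^2$ for independent $a,b$, which is at least $q^2P(g=0)P(g>q)$ for any $q>0$. Therefore
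\begin{equation}\label{conc}
P\{a:H(a,Y)>q\}\le q/2\qquad\text{for }q=n^{-1/3}.
\end{equation}
We also use Hoeffding's bound $P\{a:H(a,b)\le\frac14\}\le e^{-n/8}$.

\begin{theorem}\label{th-counter}
For every $s>0$ there is a compact metric space $X$ with $0<\HH^s(X)<\infty$ such that, for every $m$, the image of every $\frac sm$-H\"older map $X\to\R^m$ has volume zero.
\end{theorem}
\begin{proof}
Choose integers $2\le n_1<n_2<\dots$ with $e^{n_k/8}\ge n_k^s$. Put $\ell_1=1$ and $\ell_{k+1}=2^{-n_k/s}\ell_k$, so that $\ell_{k+1}\le\ell_k/n_k$. Let
$$X=\prod_{k\ge1}\{0,1\}^{n_k},\qquad d(x,x')=\max_k\ell_kH(x_k,x_k'),$$
and let $\mu$ be the product of the uniform probabilities. A \emph{cell of order $k$} is obtained by fixing $x_1,\dots,x_{k-1}$. It has diameter $\ell_k$ and measure $\ell_k^s$. In particular, $\HH^s(X)\le1$.

Consider a closed ball of radius $t$, where $\ell_{k+1}\le t<\ell_k$, and put $v=t/\ell_k$, $n=n_k$. The ball lies in one cell of order $k$, and its measure is at most $\ell_k^sP\{a:H(a,b)\le v\}$, where $b$ is fixed. If $v<1/n$, this probability is $2^{-n}\le v^s$. If $1/n\le v\le\frac14$, it is at most $e^{-n/8}\le v^s$. If $v>\frac14$, it is at most $(4v)^s$. So the ball has measure at most $(4t)^s$, and hence $\HH^s(X)\ge4^{-s}$.

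Let $f\colon X\to\R^m$ be $\alpha$-H\"older, where $\alpha=s/m$; we may assume that the constant is $1$. Fix a cell $F$ of order $k$ and put $q=n_k^{-1/3}$. For $a\in\{0,1\}^{n_k}$, let $x(a)$ be the point of $F$ with $x_k=a$ and with all later terms zero. Then $d(x(a),x(b))=\ell_kH(a,b)$. Let $y^i$ be a median of the function $a\mapsto f^i(x(a))$. Apply \eqref{conc} to the $2m$ sets $\{a:f^i(x(a))\le y^i\}$ and $\{a:f^i(x(a))\ge y^i\}$. We find that
$$|f(x(a))-y|\le(q\ell_k)^\alpha$$
for all $a$ outside an exceptional set of probability at most $mq$.

The cell of order $k+1$ containing $x(a)$ has diameter $\ell_{k+1}\le q\ell_k$. So the images of all the nonexceptional cells lie in one cube of side $4(q\ell_k)^\alpha$. The image of each exceptional cell has volume at most $\ell_{k+1}^s=2^{-n_k}\ell_k^s$. Thus $\lambda(f(F))\le(4^mq^s+mq)\mu(F)$. Summing over the cells of order $k$ and letting $k\to\infty$ gives $\lambda(f(X))=0$.
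\end{proof}

\subsection{Finite subsets of a lattice.}

Feige asked whether every set of $k^2$ points of $\Z^2$ can be mapped bijectively onto a $k\times k$ grid with a bounded Lipschitz constant. Dymond, Kalu\v za and Kopeck\'a \cite{DKK} showed that it cannot. The answer changes when the dimension is raised.

\begin{theorem}\label{th-lattice}
For natural numbers $n<m$ there is a constant $C(n,m)$ such that every set $Z\subset\Z^n$ of $k^m$ points has a bijection onto $\{1,\dots,k\}^m$ that is $\frac nm$-H\"older with constant $C(n,m)$.
\end{theorem}
\begin{proof}
Let $X=Z+I^n$, and let $\mu$ be $k^{-m}$ times the $n$-dimensional volume on $X$. The standard coverings of $\R^n$ show that $\mu$ is $n$-divisible with constants $2^n$ and $4^nk^{-m}$. Theorem \ref{th-main} gives a measure-preserving $\frac nm$-H\"older map $f\colon X\to I^m$ with constant $C'/k$, where $C'$ depends only on $n$ and $m$.

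For $j\in\{1,\dots,k\}^m$ let $Q_j=(j-I^m)/k$. The matrix with entries $k^m\mu\bigl((z+I^n)\cap f^{-1}Q_j\bigr)$, indexed by $z\in Z$ and $j$, is doubly stochastic. By the Birkhoff--K\"onig theorem, there is a bijection $z\mapsto j(z)$ along which the entries are positive. Then $f(z+I^n)$ meets $Q_{j(z)}$, and for $z\ne z'$
$$|j(z)-j(z')|\le1+C'(|z-z'|+1)^{n/m}\le(1+2C')|z-z'|^{n/m}.$$
\end{proof}

\section{Conclusion.}

For exponents below one, the existence of a H\"older map onto a cube is decided by coverings that may be chosen separately at each scale, with no relation between the scales. The construction uses randomness and Baire category, so it gives neither formulas nor small constants. For computations on cubes, the explicit maps of \cite{Sch2026,BP} remain preferable. We have not treated Lipschitz maps, for which the question of \cite{KMZ} is left open here. Nor do we know the least possible number of preimages in Theorem \ref{th-reg}, even for a square and a cube.

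\end{document}
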